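\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\intr}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\title[Full-Information Byzantine Agreement]{Full-Information Byzantine Agreement Takes Between $\log^* n$ and $\log\log n$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Byzantine agreement among $n$ players cannot be reached in a constant expected number of rounds in the full-information model. At least $(1-o(1))\log^* n$ rounds are needed, even if messages may be arbitrarily long and the corrupt players are an arbitrarily small constant proportion, fixed in advance. The proof adapts Gillott's method of steering an exposure martingale to coalitions that are chosen before any coins are tossed.

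We also give a protocol that tolerates any $t<n/3$ corrupt players and takes $O(\log\log n)$ rounds in expectation. The best earlier bound known to us is $O(\log n)$, for $t\le(1/3-\epsilon)n$.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Byzantine agreement has been a central problem of distributed computing since Pease, Shostak and Lamport \cite{PSL} introduced it in 1980. Each of $n$ players starts with a bit, and in each round every player may send a separate message to every player. Up to $t$ players are corrupt and behave arbitrarily. The honest players must all output the same bit, and if they all started with the same bit then they must output that one. For deterministic protocols the number of rounds is known exactly \cite{PSL,FL}.

\begin{theorem}[Pease, Shostak and Lamport; Fischer and Lynch]
For $t<n/3$, deterministic Byzantine agreement is possible in $t+1$ rounds and impossible in $t$ rounds.
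\end{theorem}

Randomness helps enormously if the players can keep secrets. Feldman and Micali \cite{FM} showed that with private channels a constant expected number of rounds is enough for all $t<n/3$. We ask whether this remains true without secrets.

The setting is the \emph{full-information model} with a \emph{static} adversary. The adversary chooses the corrupt players before the protocol starts. At the start of each round every honest player tosses finitely many fair coins. The adversary sees the inputs, states and coins of all players, including the coins just tossed, and then chooses the corrupt players' messages for that round. There is no limit on computation, on the number of coins or on the length of messages. Let $R(n,t)$ be the infimum, over all protocols that never err, of the worst-case expected number of rounds until every honest player has given an output.

In 2006 Ben-Or, Pavlov and Vaikuntanathan \cite{BPV} proved that $R(n,t)=O_\epsilon(\log n)$ for $t\le(1/4-\epsilon)n$, and Goldwasser, Pavlov and Vaikuntanathan \cite{GPV} extended this to $t\le(1/3-\epsilon)n$. As far as we know this has not been improved, and it has remained open whether $R(n,t)$ is bounded when $t$ is linear in $n$. Chor, Merritt and Shmoys \cite{CMS} showed that an $r$-round protocol then fails with probability at least $r^{-O(r)}$. Cohen, Haitner, Makriyannis, Orland and Samorodnitsky \cite{CHMOS} obtained stronger bounds for $r\le2$. Neither result rules out a bounded expectation. Polynomial lower bounds are known for an adversary who may corrupt players during the run \cite{BB,Efron}, but the protocols above show that those bounds fail for a static adversary.

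We settle the question in the negative, and we improve the upper bound exponentially. For fixed $\epsilon>0$ and $\epsilon n\le t<n/3$, Corollary \ref{cor:lower} and Theorem \ref{thm:upper} give
$$
(1-o(1))\log^* n\le R(n,t)\le O(\log\log n).
$$
Here $\log^{(r)}$ is the $r$-fold iterate of $\log_2$, and $\log^*n$ is the least $r$ with $\log^{(r)}n\le1$. Other logarithms are natural unless a base is shown.

Our starting point is the classical chain argument for deterministic protocols, which we present in essentially the form of Santoro and Widmayer \cite{SW}. Split the players into groups, each with fewer than $n/2$ members. A \emph{scenario} of length $r$ specifies an input bit for each group and, for each of $r$ rounds, a group $g$ and a set $T$ of groups. In that round the messages from $g$ to the groups in $T$ are withheld. Otherwise everybody follows the protocol. The scenario is \emph{settled} if by its end at least $3n/4$ players have output the same bit, and this bit is the input of some player.

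\begin{theorem}\label{thm:chain}
For every deterministic protocol and every $r$, some scenario of length $r$ is not settled.
\end{theorem}

\begin{proof}
Call two scenarios of the same length adjacent if the players' final states in them differ in at most one group. We show by induction on the length that this graph is connected. For length $0$, change the inputs one group at a time. The one-round extensions of a fixed scenario are connected, since we can empty $T$ one group at a time, after which $g$ is irrelevant. If two scenarios differ only in the states of $g$, then withholding all messages of $g$ extends them to adjacent scenarios. This completes the induction.

Two sets of $3n/4$ players share at least $n/2$ players, so adjacent settled scenarios settle on the same bit. If all scenarios were settled, those with all inputs $0$ and those with all inputs $1$ would therefore settle on the same bit, which is impossible.
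\end{proof}

Fixing all the coins of a randomised protocol makes it deterministic. So we may colour each outcome of the coins by a scenario that it leaves unsettled. An adversary who guesses the colour wins with small probability. Ours will use a few more corrupt players, who do nothing except choose their coins dishonestly, to make one colour almost certain.

For this we use an idea of Gillott \cite{Gillott}. To move a random point of the discrete cube into a given set, he exposes its coordinates in turn and flips an unfavourable coordinate with probability proportional to the martingale increment at that step. The flip probabilities depend on the point, so a static coalition cannot follow this rule. However, if we cap them at $\rho$, then all the flips fit inside a random set of density $\rho$ chosen in advance. We combine the capped rule with a separate treatment of the large increments, and with a reversible random walk that decides which colour to aim for.

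In Section 1 we prove the colouring result, and in Section 2 we deduce the lower bound. Section 3 contains the protocol. It uses different ideas and can be read on its own.

\section{The Main Tool}

Let $\Sigma=\{0,1\}^s$ and $\Omega=\Sigma^n$, with the uniform measure $\mu$. For $S\subset[n]$ write $x\sim_Sy$ if $x$ and $y$ agree outside $S$. For $B\subset\Omega$ let $\intr_SB$ be the set of $x$ such that every $y\sim_Sx$ lies in $B$. Note that $\intr_T\intr_SB=\intr_{S\cup T}B$.

\begin{theorem}\label{thm:colour}
There is an absolute constant $C_0$ with the following property. Let $m\ge2$, let $0<\delta\le1/2$, and suppose that $\log n\ge C_0\delta^{-1}\log^2(m/\delta)$. For every $F:\Omega\to[m]$ there are a colour $c$ and a set $S$ of size at most $\delta n$ such that, for all but a $\delta$ proportion of $x$, some $y\sim_Sx$ has $F(y)=c$.
\end{theorem}

It is essential for us that nothing depends on $s$. For $s=1$ results of this kind go back to Kahn, Kalai and Linial \cite{KKL}. For two colours and arbitrary $s$, Chattopadhyay and Gurumukhani \cite{CG} recently found coalitions of size $O(n/\sqrt{\log n})$, proving a conjecture of Friedgut, and Friedgut \cite{Friedgut} improved this to $O(n/\log n)$.

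The colour cannot be prescribed. If $|\Sigma|$ is about $n$, then with probability bounded away from $0$ and $1$ no player holds the symbol $0$, and a small coalition can hardly make this more likely. For this reason the case of many colours does not follow by applying the case of two repeatedly: the second application might force the exceptional set of the first. Filmus, Hambardzumyan, Hatami, Hatami and Zuckerman \cite{FHHHZ} identified this difficulty and overcame it for players who each hold one biased bit.

We first deduce a version for several rounds, by a backward induction of the kind used in \cite{RSZ,FHHHZ,CGRS}. Given $F:\Omega^r\to[m]$ and $S\subset[n]$, consider the following game. In round $i$ a fresh uniform $x^i\in\Omega$ is shown to the adversary, who replaces it by some $y^i\sim_Sx^i$. We say that $S$ \emph{forces} $c$ with probability $p$ if some strategy achieves $F(y^1,\dots,y^r)=c$ with probability at least $p$.

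\begin{corollary}\label{cor:rounds}
There is an absolute constant $C_1$ with the following property. Let $0<\delta\le1/2$ and $\ell\ge\max(\log m,C_1/\delta)$, and suppose that $\log^{(r)}n\ge\ell^4$. For every $F:\Omega^r\to[m]$, some set of at most $2r\delta n$ players forces some colour with probability $1-r\delta$.
\end{corollary}

\begin{proof}
Take $C_1=\max(8C_0,6)$. Put $\ell_0=\ell$, $\ell_i=\exp(\ell_{i-1}^3)$ and $n_i=\lceil\sqrt{\ell_i}\,\rceil$. Then $\ell_i^4\le2^{\ell_{i-1}^4}$, so $n_i\le n$ for $i\le r$.

We construct lists $\mathcal{L}_i$ of at most $e^{\ell_i}$ pairs $(c,S)$, each with $|S|\le2i\delta n$, such that for every $F:\Omega^i\to[m]$ there is a pair in $\mathcal{L}_i$ for which $S$ forces $c$ with probability $1-i\delta$. Let $\mathcal{L}_0$ consist of the pairs $(c,\emptyset)$. Given $\mathcal{L}_{i-1}$, split the players into $n_i$ blocks of size at most $2n/n_i$. Let $\mathcal{L}_i$ consist of the pairs $(c,S\cup S')$, where $(c,S)\in\mathcal{L}_{i-1}$ and $S'$ is a union of at most $\delta n_i$ blocks. There are at most $e^{\ell_{i-1}}2^{n_i}\le e^{\ell_i}$ of these.

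Given $F:\Omega^i\to[m]$, colour each $y\in\Omega$ by a pair in $\mathcal{L}_{i-1}$ that works for $F(y,\cdot)$. Regard each block as one player, adding unused bits so that the alphabets are equal. Theorem \ref{thm:colour} applies, since
$$
C_0\delta^{-1}\big(\ell_{i-1}+\log(1/\delta)\big)^2\le\ell_{i-1}^3/2\le\log n_i.
$$
So some $S'$ as above forces a fixed pair $(c,S)$ in the first round with probability $1-\delta$, and $S$ plays the remaining rounds.
\end{proof}

Here is the plan for Theorem \ref{thm:colour}. For each colour we consider the points from which a suitable coalition cannot reach that colour. These sets are hard to leave, and they have no common point. We run random walks whose steps are made by very small coalitions. If walks from one starting point typically found all the sets, we could superpose them to obtain a common point. So for some colour the walks often miss. The probability of missing is a function of the starting point that very small coalitions can barely change. Steering shows that such a function becomes almost constant when averaged over a suitable set of at most $\delta n/2$ players, and those players complete the coalition.

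We begin with the steering. Write
$$
\osc_Sf(x)=\max_{y\sim_Sx}f(y)-\min_{y\sim_Sx}f(y).
$$
For $f$ on $\{-1,1\}^N$, let $I_i(f)=\frac14\E(f(x)-f(x^{\oplus i}))^2$, where $x^{\oplus i}$ is $x$ with coordinate $i$ flipped. Let $\En(f)=\sum_iI_i(f)=\sum_U|U|\hat f(U)^2$. We use the logarithmic Sobolev inequality of Gross \cite{Gross}.

\begin{theorem*}
Every non-zero $u:\{-1,1\}^N\to\mathbb{R}$ satisfies $\E\big(u^2\log(u^2/\E u^2)\big)\le2\En(u)$.
\end{theorem*}

\begin{lemma}\label{lem:steer}
Let $0<\rho<1$ and let $f:\{-1,1\}^N\to[0,1]$ satisfy $I_i(f)\le\rho^3$ for all $i$. Let $X$ be uniform, and let $Q$ contain each coordinate with probability $\rho$, independently of the others and of $X$. Then
$$
\Var f\le6\,\E\osc_Qf(X)+\frac{4\En(f)}{\log(1/\rho)}.
$$
\end{lemma}

\begin{proof}
Write $f=\E f+\sum_ia_ix_i$, where $a_i$ depends only on $x_1,\dots,x_{i-1}$. Put $P_i=\min(|a_i|,\rho)$, $u_i=|a_i|-P_i$ and $V=\sum_iP_i^2$. Then
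\begin{equation}\label{eq:split}
\Var f=\sum_i\E a_i^2\le2\E V+2\sum_i\E u_i^2.
\end{equation}

For the first term, take independent uniform $\xi_i\in[0,1]$ and let $Q=\{i:\xi_i<\rho\}$. Build a point $Z$ one coordinate at a time, setting $Z_i=\sgn a_i(Z)$ if $\xi_i<P_i(Z)$ and $Z_i=X_i$ otherwise. Then $Z\sim_QX$, and the mean of $Z_i$ given $Z_1,\dots,Z_{i-1}$ is $P_i\sgn a_i$. Hence
$$
\E\osc_Qf(X)\ge\E f(Z)-\E f(X)=\sum_i\E\big(|a_i(Z)|P_i(Z)\big)\ge\E V(Z).
$$
The density of $Z$ is $g=\prod_i(1+x_iP_i\sgn a_i)$. Since $\log(1+y)\le y$, we have $\E\log g(Z)\le\E V(Z)$. By Jensen's inequality,
$$
\E e^{-V(X)}=\E\big(e^{-V(Z)}/g(Z)\big)\ge e^{-2\E V(Z)}.
$$
Under the uniform measure, the mean of $\sum_{j\ge i}a_j^2$ given $x_1,\dots,x_{i-1}$ is a conditional variance of $f$, so it is at most $1/4$. Thus $\E V^2\le2\E\sum_iP_i^2\sum_{j\ge i}a_j^2\le\frac12\E V$, and
$$
2\E V(Z)\ge1-\E e^{-V}\ge\E V-\tfrac12\E V^2\ge\tfrac34\E V.
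$$
So the first term of \eqref{eq:split} is at most $\frac{16}3\E\osc_Qf(X)$.

For the second term we argue as Falik and Samorodnitsky \cite{FS} and Rossignol \cite{Rossignol} do. As $\E a_i^2\le I_i(f)\le\rho^3$, we have $\Pb(u_i\ne0)\le\rho$. Jensen's and Gross's inequalities give
$$
\log(1/\rho)\,\E u_i^2\le2\En(u_i)\le2\En(a_i).
$$
Finally, $a_ix_i$ is the sum of the Fourier terms of $f$ with largest index $i$, so $\sum_i\En(a_i)\le\En(f)$.
\end{proof}

\begin{definition}[$L$-resilient]
A function $\psi:\Omega\to[0,1]$ is $L$-resilient if $\E\big((\osc_S\psi)^2\big)\le L|S|/n$ for every $S\subset[n]$.
\end{definition}

Let $\E_S\psi$ denote the average of $\psi$ over the coordinates in $S$, and let $\Var_j\psi$ denote its variance in coordinate $j$. The next proof passes from $\Sigma$ to a few bits by sorting, as in \cite{BKKKL}.

\begin{lemma}\label{lem:average}
Let $L\ge100$ and $n\ge L^{20}$, and let $\psi$ be $L$-resilient. There is a set $S$ of size at most $130n\log^2L/\log n$ with $\Var(\E_S\psi)\le1/L$.
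\end{lemma}

\begin{proof}
We claim that if $v=\Var\psi\ge1/L$, then
\begin{equation}\label{eq:influence}
\sum_j\E\Var_j\psi\ge\frac{v\log n}{128\log L}.
\end{equation}
This suffices. Averaging over coordinate $j$ preserves $L$-resilience, by Jensen's inequality, and lowers the variance by $\E\Var_j\psi$. So while the variance is at least $1/L$, one more coordinate multiplies it by at most $1-\log n/(128n\log L)$.

To prove the claim, order $\Sigma$ lexicographically and sort the values of $\psi$ into increasing order on every line in direction $j$. Sorting preserves pointwise inequalities between two functions on $\Sigma$, and it does not increase their $L^2$ distance. Hence $v$ is unchanged and no $\E\Var_i\psi$ increases. Resilience is also preserved. If $j\in S$ then $\osc_S\psi$ is unchanged. If $j\notin S$, let $\psi^-$ and $\psi^+$ be the minimum and maximum of $\psi$ over the coordinates in $S$. The sorted $\psi$ lies between the sorted $\psi^-$ and the sorted $\psi^+$, whose $L^2$ distance has not increased. Sorting in each direction in turn, we may therefore assume that $\psi$ is increasing in every coordinate.

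Let $k=\lceil2\log_2L\rceil\le4\log L$. By appending unused bits we may assume that $s\ge k$. Let $f$ be the conditional expectation of $\psi$ given the first $k$ bits of each player. These bits split each line into $2^k$ intervals, and the oscillations of $\psi$ on the intervals sum to at most its oscillation on the line. The Efron--Stein inequality, applied to the remaining bits of each player, gives
$$
v-\Var f\le\sum_j2^{-k-2}\,\E\big((\osc_{\{j\}}\psi)^2\big)\le\frac1{4L}\le\frac v4.
$$
Put $\rho=n^{-1/4}$. If bit $i$ belongs to player $j$, then $I_i(f)\le\E\Var_j\psi\le L/n\le\rho^3$, so Lemma \ref{lem:steer} applies. The bits in $Q$ belong to at most $k\rho n$ players on average, so resilience gives
$$
6\,\E\osc_Qf(X)\le6\sqrt{Lk\rho}\le6\sqrt k/L^2\le v/4.
$$
Therefore $v/2\le16\En(f)/\log n\le(16k/\log n)\sum_j\E\Var_j\psi$, which proves \eqref{eq:influence}.
\end{proof}

Next we construct the random walks.

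\begin{lemma}\label{lem:walk}
Let $B\subset\Omega$ and $\tau>0$. There are uniformly distributed points $Y,X\in\Omega$ and random sets $S^+,S^-\subset[n]$, on one probability space, with the following properties.
\begin{enumerate}
\item[(i)] $X$ and $Y$ agree outside $S^+\cup S^-$.
\item[(ii)] $S^+$ is independent of $Y$, $S^-$ is independent of $X$, and each has expected size at most $\tau$.
\item[(iii)] The function $\phi(y)=\Pb(X\in B\mid Y=y)$ is $(n/\tau)$-resilient, and $\E(1_B(1-\phi)^M)\le1/M$ for every positive integer $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{move} $\alpha$ is a non-empty set $S_\alpha\subset[n]$ together with a map $T_\alpha:\Omega\to\Omega$ such that $T_\alpha(x)\sim_{S_\alpha}x$ for all $x$. Let $\mathcal{W}$ be the set of non-negative weightings $w$ of the moves with $\sum_\alpha w_\alpha|S_\alpha|=\tau$. Define
\begin{align*}
\mathcal{D}_w(\phi,\psi)&=\sum_\alpha w_\alpha\,\E\big((\phi-\phi\circ T_\alpha)(\psi-\psi\circ T_\alpha)\big),\\
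H(w,\phi)&=\E\big((\phi-1_B)^2\big)+\mathcal{D}_w(\phi,\phi).
\end{align*}
The function $H$ is affine in $w$ and strictly convex in $\phi$. By the minimax theorem it has a saddle point $(w,\phi)$ in $\mathcal{W}\times[0,1]^\Omega$. Thus $\phi$ minimises $H(w,\cdot)$, and for every $w'\in\mathcal{W}$,
$$
\mathcal{D}_{w'}(\phi,\phi)\le H(w',\phi)\le H(w,\phi)\le H(w,1/2)=1/4.
$$
For non-empty $S$, there is a move on $S$ that changes $\phi$ by at least $\frac12\osc_S\phi(x)$ at every $x$. Putting all of $w'$ on this move shows that $\phi$ is $(n/\tau)$-resilient.

For each $x$ and $\alpha$, draw an arc of weight $w_\alpha$ from $x$ to $T_\alpha(x)$. Start a walk at a uniform point $Y$. At $x$, the walk may follow an outgoing arc forwards, follow an incoming arc backwards, or stop. A loop may be followed in either direction, and stopping has weight $1$. The walk picks an option with probability proportional to its weight. Let $X$ be the point where it stops. Let $S^+$ and $S^-$ be the unions of the sets $S_\alpha$ over the forward and backward steps respectively. Then (i) holds.

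Let $d(x)$ be the total weight of the options at $x$. A trajectory through $x_0,\dots,x_l$ along arcs of types $\alpha_1,\dots,\alpha_l$ has probability
$$
\frac{w_{\alpha_1}\cdots w_{\alpha_l}}{|\Omega|\,d(x_0)\cdots d(x_l)},
$$
and so does its reversal. Hence $(X,S^-)$ has the same law as $(Y,S^+)$. Every point has exactly one outgoing arc of each type. So, whatever the past, a choice that is not a backward step is a stop or a forward step of type $\alpha$ in the proportions $1:w_\alpha$. The sequence of types of the forward steps is therefore independent of $Y$, and $\alpha$ occurs in it $w_\alpha$ times on average. This gives (ii).

Let $h(y)=\Pb(X\in B\mid Y=y)$. Conditioning on the first choice gives
$$
h(y)-1_B(y)+\sum w_\alpha\big(h(y)-h(y')\big)=0,
$$
where the sum is over the steps $y\to y'$ available at $y$. Multiplying by any function $\psi$ and averaging, we get
\begin{equation}\label{eq:harmonic}
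\E\big((h-1_B)\psi\big)+\mathcal{D}_w(h,\psi)=0.
\end{equation}
So $h$ is the unique minimiser of $H(w,\cdot)$, that is, $h=\phi$. Now take $\psi=(1-\phi)^M$. This is a decreasing function of $\phi$, so $\mathcal{D}_w(\phi,\psi)\le0$. By \eqref{eq:harmonic}, $\E(1_B\psi)\le\E(\phi(1-\phi)^M)\le1/M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:colour}]
Put $\lambda=2/(\delta n)$. For each colour $c$ choose $S_c$ to minimise $\mu(\intr_S\{F\ne c\})+\lambda|S|$ over all $S$, and let $B_c=\intr_{S_c}\{F\ne c\}$. Then $|S_c|\le\delta n/2$, the sets $B_c$ have no common point, and minimality gives
\begin{equation}\label{eq:robust}
\mu(B_c\setminus\intr_UB_c)\le\lambda|U|\qquad\text{for all }U\subset[n].
\end{equation}

Let $M=\lceil4m/\delta\rceil$ and define $\tau$ by $(mM)^2\lambda\tau=1/2$. Apply Lemma \ref{lem:walk} to each $B_c$, obtaining a function $\phi_c$. From a single uniform point $Y$ run $M$ walks for each colour, all independent given $Y$. For a walk $a$ with data $(X_a,S_a^+,S_a^-)$, put
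$$
U_a=S_a^-\cup\bigcup_{b\ne a}S_b^+.
$$
By (ii), the family $(S_b^+)_{b\ne a}$ is independent of $(Y,X_a,S_a^-)$, and $S_a^-$ is independent of $X_a$. Hence $U_a$ is independent of $X_a$, and $\E|U_a|\le mM\tau$. By \eqref{eq:robust} and a union bound, the following holds with probability at least $1/2$: whenever a walk $a$ of colour $c$ ends in $B_c$, it ends in $\intr_{U_a}B_c$.

Suppose that this happens, and that for every $c$ we can select a walk of colour $c$ ending in $B_c$. If $a\ne b$ and $j\notin U_a\cup U_b$, then $j$ lies in none of $S_a^\pm,S_b^\pm$, so $(X_a)_j=Y_j=(X_b)_j$. Hence there is a point $Z$ with $Z\sim_{U_a}X_a$ for every selected $a$. It lies in every $B_c$, a contradiction.

It follows that $\sum_c\E\big((1-\phi_c)^M\big)\ge1/2$. Fix $c$ such that $\psi=(1-\phi_c)^M$ has $\E\psi\ge1/(2m)$. As $\osc_S\psi\le M\osc_S\phi_c$, the function $\psi$ is $L$-resilient with
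$$
L=M^2n/\tau=4m^2M^4/\delta.
$$
We have $\log L=O(\log(m/\delta))$. So if $C_0$ is large enough, Lemma \ref{lem:average} gives a set $S$ with $|S|\le\delta n/2$ and $\Var(\E_S\psi)\le1/L\le M^{-2}$. Let $D=\intr_SB_c$. Then $D\subset B_c$, and $1_D$ does not depend on the coordinates in $S$. By (iii) and Cauchy--Schwarz,
$$
\frac1M\ge\E(1_D\psi)=\E(1_D\,\E_S\psi)\ge\frac{\mu(D)}{2m}-\frac1M.
$$
Thus $\mu(D)\le\delta$. Since $D=\intr_{S\cup S_c}\{F\ne c\}$, the set $S\cup S_c$ is as required.
\end{proof}

\section{The Lower Bound}

The following theorem applies to all protocols, including those that are allowed to err. It shows that a short protocol can be made to fail almost always.

\begin{theorem}\label{thm:lower}
There is an absolute constant $C$ with the following property. Let $0<\epsilon\le1/4$ and $r\ge1$, and suppose that $\log^{(r)}n\ge(Cr^2/\epsilon)^4$. For every protocol there are inputs and a static adversary, corrupting at most $\epsilon n$ players, for which the honest players achieve Byzantine agreement within $r$ rounds with probability at most $\epsilon$.
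\end{theorem}

\begin{proof}
Let $C=\max(15,4C_1)$. Split the players into $G=\lceil4r/\epsilon\rceil$ groups of size at most $2n/G\le n/8$. The number of scenarios of length $r$ is
$$
m=2^G(G2^G)^r\le e^{15r^2/\epsilon}.
$$
Choose $s$ so that no player tosses more than $s$ coins in any of the first $r$ rounds. An element of $\Omega^r$ then specifies all the coins, and hence a deterministic protocol. Colour it by a scenario that this protocol does not settle, using Theorem \ref{thm:chain}.

Apply Corollary \ref{cor:rounds} with $\delta=\epsilon/(4r)$ and $\ell=Cr^2/\epsilon$. We obtain a set $S$ of at most $\epsilon n/2$ players that forces a fixed scenario $\sigma$ with probability $1-\epsilon$. Use the inputs of $\sigma$. Corrupt $S$ and the groups whose messages $\sigma$ withholds. There are at most $r$ such groups, so they contain at most $\epsilon n/2$ players.

In each round the adversary tosses coins for the corrupt players, looks at all the coins of that round, and changes those of $S$ according to the forcing strategy. The corrupt players follow the protocol with the resulting coins, except that they withhold messages as $\sigma$ prescribes. The run is exactly the scenario $\sigma$ for these coins, so with probability at least $1-\epsilon$ it is not settled. At least $3n/4$ players are honest, so a run in which they achieve Byzantine agreement is settled.
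\end{proof}

\begin{corollary}\label{cor:lower}
If $t/n$ is bounded away from $0$, then $R(n,t)\ge(1-o(1))\log^*n$.
\end{corollary}

\begin{proof}
Fix a small $\epsilon>0$ with $\epsilon n\le t$ and take $r=\lfloor(1-\epsilon)\log^*n\rfloor$. Then $\log^{(r)}n$ exceeds a tower of twos of height at least $\epsilon\log^*n-1$, so Theorem \ref{thm:lower} applies for large $n$. A protocol that never errs can therefore be made to take more than $r$ rounds with probability at least $1-\epsilon$. Now let $\epsilon$ tend to $0$.
\end{proof}

\section{The Upper Bound}

\begin{theorem}\label{thm:upper}
For all $t<n/3$ we have $R(n,t)=O(\log\log n)$. This is achieved by a protocol whose messages have length polynomial in $n$.
\end{theorem}

The aim is to elect a committee of constant size that contains an honest player. With a broadcast channel this takes $\log^*n+O(1)$ rounds \cite{RZ,Feige}. We use the veto method of Russell and Zuckerman \cite{RZ}, as did \cite{BPV}. Without broadcast the players may disagree about which committees have survived, and in \cite{BPV} it takes order $\log n$ rounds to resolve this. We leave the disagreement unresolved until the end. We maintain only that the players' lists have a common member and a small union, and we shrink the union using random scores.

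Three standard procedures will be used, often many times in parallel. A missing or malformed message is replaced by a default value.

\emph{Averaging} \cite{DLPSW}. Each player sends a number to everyone, discards the $t$ largest and the $t$ smallest numbers received, and takes the midpoint of the range of the rest. This range lies within the range of the honest numbers and contains their median, because there are at least $2t+1$ honest players. So the honest numbers stay within their old range, and their spread is at least halved.

\emph{Echoing} \cite{Dolev}. A sender sends a value to everyone, and everyone forwards what they received to everyone. A player accepts a value if at least $n-t$ players forwarded it. All honest players accept the value of an honest sender. Two honest players never accept different values from one sender, since any two sets of $n-t$ players share an honest player.

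\emph{King step} \cite{BGP}. The players start with bits and average twice, so the honest numbers differ by at most $1/4$. A designated king rounds its number to a nearest bit and sends that to everyone. A player whose number is $0$ or $1$ keeps it, and the others adopt the king's bit. If the king is honest, the honest players end with the same bit. If they began with the same bit then they keep it, even if they disagree about who is king.

For a large integer $u$, let $k=\lfloor(\log_2u)/20\rfloor$, and let $q$ be the power of two with $u/(10\log u)<q\le u/(5\log u)$.

\begin{lemma}\label{lem:design}
There is an absolute constant $K\in\mathbb{N}$ such that, for all large $u$, there is a family of $u^{13}$ triples $(A,J,h)\in[u]^{\lceil\sqrt u\rceil}\times[u]^{Kk}\times[q]^u$ with the following properties.
\begin{enumerate}
\item[(a)] For every $D\subset[u]$, all but at most $u$ of the triples have at most a $|D|/u+u^{-1/8}$ proportion of the entries of $A$ in $D$, and at most a $|D|/u+0.01$ proportion of the entries of $J$ in $D$.
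\item[(b)] For every $v\in[q]^u$, some triple has $h_i\ne v_i$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the triples independently and uniformly. If $K$ is large, Hoeffding's inequality shows that a given triple is exceptional for a given $D$ with probability at most $2u^{-14}$. So (a) fails with probability at most $2^u(u^{13}\cdot2u^{-14})^u=(4/u)^u$. Since $(1-1/q)^u\ge u^{-11}$, property (b) fails with probability at most $q^ue^{-u^2}$. Both bounds tend to $0$.
\end{proof}

Let $u_*$ be a large absolute constant. Put $u_0=n$ and $u_{j+1}=\lceil\sqrt{u_j}\,\rceil$, stopping at the first index $j_*$ with $u_{j_*}\le u_*$. Then $j_*=O(\log\log n)$, and by the choice of $u_*$ we may assume that
\begin{equation}\label{eq:sums}
\sum_{j<j_*}u_j^{-1/8}\le\frac1{150},\qquad\sum_{j<j_*}\big(u_j^{-1}+Ku_j^{-1/4}\big)\le\frac12.
\end{equation}

We fix in advance a tree whose vertices are called \emph{candidates}. A candidate at depth $j$ has a \emph{committee} of $u_j$ seats, each held by a player. A player may hold several seats, and uses independent coins for every seat and every candidate. The committee of the root consists of all the players. For $j<j_*$, a candidate at depth $j$ has one child for each triple $(A,J,h)$ of Lemma \ref{lem:design} with $u=u_j$. The child's committee consists of the holders of the parent's seats listed in $A$. The child also has a \emph{jury}, obtained in the same way from $J$, which is divided into $K$ \emph{panels} of $k$ seats. The tree has $n^{O(1)}$ vertices.

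Now fix the corrupt players. Call the root \emph{good}. Call a child of a good candidate good if it is not an exception in (a), where $D$ is the set of corrupt seats in its parent's committee. By \eqref{eq:sums}, the corrupt proportion is at most $0.34$ in the committee of a good candidate and at most $0.35$ in its jury. Call a panel \emph{sound} if it has at most $0.35k$ corrupt seats. Every good candidate other than the root has a sound panel.

Each honest player $p$ keeps a list $W_p$ of candidates at the current depth. Let $U$ be the union of these lists. For $b\in[K]$, the following procedure is called \emph{thinning with panel $b$}. Its first three steps are carried out in parallel for all candidates $a$ at that depth. Put $\gamma=k/300$.
\begin{enumerate}
\item[1.] Player $p$ starts with $2k$ if $a\in W_p$ and with $0$ otherwise. The players average ten times, obtaining numbers $w_p(a)$.
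\item[2.] Each seat in panel $b$ of $a$ sends everyone a fresh random bit, equal to $1$ with probability $2^{-8}$.
\item[3.] Player $p$ adds to $w_p(a)$ the number of ones it received from this panel. The players average ten more times, obtaining numbers $z_p(a)$.
\item[4.] The new list of $p$ consists of those $a$ with $z_p(a)\ge\max_{a'}z_p(a')-2\gamma$.
\end{enumerate}

\begin{lemma}\label{lem:thin}
Let $k$ be large, and suppose that the honest lists have a common member. After thinning with panel $b$ they still have one, and $U$ has gained no members. Let $N$ and $N'$ count the members of $U$ whose panel $b$ is sound, before and after. Then, given the past,
$$
\E N'\le2^{-k}N+2^{4.2k}.
$$
\end{lemma}

\begin{proof}
For each $a$, the honest values of $w_p(a)$ have spread at most $3k/2^{10}\le\gamma$, and so do those of $z_p(a)$. Hence a candidate that maximises $z_p$ for one honest player lies in every new honest list. A common member of the old lists has $z_p\ge2k$, while a candidate outside $U$ has $z_p\le k$. So $U$ gains no members.

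Let $\mathcal{G}$ be the set of the $N$ candidates in the statement. Fix an honest player $p_0$ and put $w=w_{p_0}$. Condition on everything before step 2, so that $w$ is fixed. For $a\in\mathcal{G}$ let $k_a\ge0.65k$ be the number of honest seats in panel $b$, and let $Y_a$ be the number of them that send $1$. The $Y_a$ are independent binomial variables. Whatever the adversary does, every honest $p$ has
$$
w(a)+Y_a-\gamma\le z_p(a)\le w(a)+Y_a+\gamma+0.35k.
$$
Let $d=\lfloor0.4k\rfloor$, which exceeds $0.35k+4\gamma$. Then $a\in\mathcal{G}$ can remain in $U$ only if $Y_a+d>\theta_a$, where
$$
\theta_a=\max_{a'\in\mathcal{G}\setminus\{a\}}\big(w(a')+Y_{a'}\big)-w(a)
$$
and an empty maximum is $-\infty$.

We have $\Pb(Y_a\ge k/4)\le2^k2^{-2k}=2^{-k}$. If $0\le y<k/4$ then $y+d\le k_a$, and so
$$
\frac{\Pb(Y_a=y)}{\Pb(Y_a=y+d)}=\frac{\binom{k_a}{y}}{\binom{k_a}{y+d}}\,255^d\le2^{4.2k}.
$$
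Since $\theta_a$ is independent of $Y_a$, the candidate $a$ remains with probability at most $2^{-k}+2^{4.2k}\Pb(Y_a>\theta_a)$. The events $\{Y_a>\theta_a\}$ are disjoint, so summing over $\mathcal{G}$ gives the result.
\end{proof}

The comparison with the event of being the unique maximum is a familiar device in the analysis of randomly perturbed scores. Freitas, Kuznetsov and Tonkikh \cite{FKT} have also combined approximately agreed weights with random scores, in a setting where the scores can be kept secret.

\begin{proof}[Proof of Theorem \ref{thm:upper}]
We first describe the election. Initially every list contains just the root. Say that \emph{stage $j$ is reached} if the honest lists consist of good candidates at depth $j$, they have a common member, and $|U|\le u_j$. Suppose that stage $j<j_*$ is reached, and write $u=u_j$.

For every candidate $a$ at depth $j$, each seat $i$ of its committee chooses a uniform element of $[q]$ and sends it by echoing. Player $p$ replaces each $a\in W_p$ by those of its children $(A,J,h)$ for which there is no $i$ such that $p$ accepted $h_i$ from seat $i$ of $a$. The honest players accept at most one value from each seat between them. So by (b), a common member of the old lists has a child in all the new lists.

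The new union has size at most $u^{14}$. The members of the old union have at most $u^2$ children that are not good. Each of these escapes the vetoes of its parent's honest seats with probability at most $(1-1/q)^{0.66u}\le u^{-3}$. Hence with probability at least $1-1/u$ the new union contains only good candidates. Assume that it does.

Now for each $b\in[K]$ in turn, thin $300$ times with panel $b$. By Lemma \ref{lem:thin}, the expected number of remaining candidates whose panel $b$ is sound is at most
$$
2^{-300k}u^{14}+2\cdot2^{4.2k}\le2^{5k}\le u^{1/4}.
$$
Every candidate in $U$ has a sound panel, so $\E|U|\le Ku^{1/4}$. By Markov's inequality, $|U|\le u_{j+1}$ with probability at least $1-Ku^{-1/4}$.

Each stage takes $O(1)$ rounds, and by \eqref{eq:sums} stage $j_*$ is reached with probability at least $1/2$. To finish the election, the players treat all the leaves $a$ in parallel. Player $p$ starts with the indicator of $a\in W_p$, and they perform one king step for each seat of the committee of $a$. Each player elects the first leaf for which it ends with $1$, or an arbitrary leaf if there is none.

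Suppose that stage $j_*$ was reached. For $a\in U$ one of the kings is honest, so the honest players agree. For $a\notin U$ they all keep $0$, and for a common member they all keep $1$. So they all elect the same good leaf.

It remains to use the election in the usual way. Each player holds a bit, initially its input, and the following cycle is repeated.
\begin{enumerate}
\item[1.] The players average their bits twice. A player who obtains exactly $0$ or $1$ outputs it, unless it has given an output before. Every player rounds its number to a nearest bit.
\item[2.] The players hold an election. They then perform king steps on their bits, each player taking the seats of its elected committee as the successive kings.
\end{enumerate}
A player halts at the end of the cycle after the one in which it gives its output.

Consider the first cycle in which an honest player outputs a bit. The honest numbers differ by at most $1/4$, so all honest players round to that bit. King steps preserve unanimity, so they all output it by the next cycle. If the honest inputs are equal, they are output in the first cycle. Thus the protocol never errs.

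In each cycle before the first output, whatever has happened earlier, the election succeeds with probability at least $1/2$. One of the kings is then honest, and all honest players give their outputs in the next cycle. So the expected number of cycles is $O(1)$, and each takes $O(\log\log n)$ rounds. Every message carries polynomially many bits for each of polynomially many candidates.
\end{proof}

\section{Concluding Remarks and Further Research}

We have shown that $R(n,t)$ is unbounded for linear $t$, but we have not determined its order. The method of Section 2 cannot do so unless the answer is $\log^*n$. It commits to one scenario in advance and then treats the coins as if they were broadcast, and the coin-flipping protocols of \cite{RZ,Feige} show that the conclusion of Corollary \ref{cor:rounds} fails after $\log^*n+O(1)$ rounds. A stronger adversary would have to use inconsistent messages to keep many candidates alive at once.

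\begin{question}
Is $R(n,\lfloor n/4\rfloor)$ of order $\log\log n$? Does it at least grow faster than $\log^*n$?
\end{question}

For fixed $r$, Theorem \ref{thm:lower} shows that $O_r(n/(\log^{(r)}n)^{1/4})$ corrupt players can defeat any $r$-round protocol. We have made no attempt to optimise the exponent, since we do not know whether the number of logarithms is right.

\begin{question}
For each fixed $j$, is $R(n,\lfloor n/\log^{(j)}n\rfloor)$ bounded as $n\to\infty$?
\end{question}

\end{document}
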